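\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\re}{\mathrm{Re}\,}
\newcommand{\im}{\mathrm{Im}\,}
\newcommand{\uns}{\mathrm{u}}
\newcommand{\sta}{\mathrm{s}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\X}{\mathsf{X}}
\newcommand{\Y}{\mathsf{Y}}
\newcommand{\nn}{\mathsf{n}}
\newcommand{\eps}{\epsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}

\title{Breakdown or persistence of the 2D heteroclinic connection in the Hopf-zero singularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
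\maketitle

\section*{Summary}

In analytic unfoldings of the Hopf-zero singularity, the two-dimensional invariant manifolds of two saddle-foci agree to all orders along a curve of parameters. The known formula for their distance has relative error $\OO(1/|\log\mu|)$, and it is only an upper bound when a Stokes constant vanishes. We determine the behavior of this distance with no hypothesis on the terms of order three and higher, in both the conservative and the dissipative case. Either the manifolds coincide along an analytic curve, and then they are the level spheres of an analytic function, or their distance has a complete asymptotic expansion with a nonzero leading term. The size of this term is governed by two integers, all of whose values occur. Its relative error is $\OO(\sqrt\mu)$, which is optimal.

{\sl Keywords:} Exponentially small splitting, Hopf-zero bifurcation, Stokes constant, Borel summability.

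\section{Introduction}

A Hopf-zero singularity is an equilibrium of a vector field in $\R^3$ with eigenvalues $0,\pm i\alpha_0$, $\alpha_0>0$. We consider the class of real analytic unfoldings $X_{\mu,\nu}$ studied by Baldom\'a, Castej\'on and Seara in~\cite{BCS18a,BCS18b}; see also~\cite{GH90}. With $w=x+iy$, they have the form
\begin{equation}\label{family}
\begin{aligned}
\dot w&=\big(\nu-\beta_1z-i(\alpha_0+\alpha_1\nu+\alpha_2\mu+\alpha_3z)\big)w+\OO_3,\\
\dot z&=-\mu+z^2+\gamma_2|w|^2+\gamma_3\mu^2+\gamma_4\nu^2+\gamma_5\mu\nu+\OO_3,
\end{aligned}
\end{equation}
where $\alpha_0,\beta_1,\gamma_2>0$ and $\OO_3$ denotes analytic terms of order at least three in $(x,y,z,\mu,\nu)$. In the \emph{conservative case} one is given a divergence free family $X_\mu$, and $\beta_1=1$. We regard it as the slice $\nu=0$ of $X_\mu+\nu(x,y,0)$.

For small $\mu>0$ and $\nu=\OO(\mu)$ there are two saddle-foci $\bar S_\pm=(0,0,\pm\sqrt\mu)+\OO(\mu)$. The unstable manifold of $\bar S_-$ and the stable manifold of $\bar S_+$ are two-dimensional, and both follow the ellipsoid $z^2+\frac{\gamma_2}{\beta_1+1}|w|^2=\mu$. Each of them first meets the plane $z=\sqrt\mu\tanh(\beta_1u)$ in a closed curve around the vertical axis. Let $\bar D(u,\theta,\mu,\nu)$ be the value of $|w|$ on the unstable curve minus its value on the stable one, at $\arg w=\theta$. For a suitable $\nu=\nu_0(\mu)$ this signed distance is smaller than every power of $\mu$. The problem is to find its size.

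\subsection{Generic and degenerate unfoldings. Main result}

In~\cite{BCS18a} the higher order terms are multiplied by $(\sqrt\mu)^q$. For $q>0$ the distance is then approximated by a Melnikov function, and for the general family, $q=0$, one gets an upper bound. The sequel~\cite{BCS18b} proves, for $q=0$, that along a curve of parameters
\begin{equation}\label{known}
\bar D=\mu^{-\frac12-\frac1{\beta_1}}e^{-\frac{\alpha_0\pi}{2\beta_1\sqrt\mu}}\cosh^{1+\frac2{\beta_1}}(\beta_1u)
\left[\re\big(\mathcal C^*e^{i(\theta+\bar\vartheta)}\big)+\OO\Big(\frac1{|\log\mu|}\Big)\right],
\end{equation}
with an explicit phase $\bar\vartheta(u,\mu)$ and a Stokes constant $\mathcal C^*$. To our knowledge this is the best available result. When $\mathcal C^*=0$ it does not decide whether the manifolds split.

Let $\ell_\pm$ be the real eigenvalue at $\bar S_\pm$, and let $\rho_\pm$ and $\varpi_\pm>0$ be the real and imaginary parts of a complex one. Put
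\begin{equation}\label{kappas}
\kappa_1=-\frac14\Big(\frac{\ell_+}{\rho_+}+\frac{\ell_-}{\rho_-}\Big),\qquad
\kappa_2=\frac14\Big(\frac{\varpi_+}{\rho_+}+\frac{\varpi_-}{\rho_-}\Big).
\end{equation}

\begin{theorem}\label{main}
Let $X_{\mu,\nu}$ be any real analytic family of the form~\eqref{family}, and fix $T_0,K_0>0$. There is a real analytic function $\nu_0(\mu)=\OO(\mu)$, defined for small $\mu>0$, such that exactly one of the following holds.
\begin{enumerate}
\item[(A)] \emph{Persistence.} The function $\nu_0$ is analytic at $\mu=0$. There is a real analytic function $\mathcal U(x,y,z)$, with $2$-jet $z^2+\frac{\gamma_2}{\beta_1+1}(x^2+y^2)$ at the origin, such that for $\nu=\nu_0(\mu)$ the closure of each of the two manifolds is the sphere $\{\mathcal U=\mu\}$.
\item[(B)] \emph{Breakdown.} There are integers $m\ge1$ and $n\ge0$, a complex constant $\mathcal C_0\neq0$, and analytic functions $L(u)\in\R$ and $\mathcal C_j(u,\theta)\in\mathbb C$, $j\ge1$, such that for every $k\geq1$
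\begin{align}\label{mainformula}
\bar D(u,\theta,\mu,\nu_0(\mu))={}&\mu^{n-\frac12-\kappa_1}\,e^{-\frac{m\alpha_0\pi}{2\beta_1\sqrt\mu}}\cosh^{1+\frac2{\beta_1}}(\beta_1u)\notag\\
&\times\bigg[\re\Big(e^{im(\theta+\vartheta)}\sum_{j=0}^{k-1}\mathcal C_j\,\mu^{j/2}\Big)+\OO(\mu^{k/2})\bigg].
\end{align}
Here $\vartheta=\alpha_0u/\sqrt\mu+L(u)+\kappa_2\log\mu$. The numbers~\eqref{kappas} are evaluated at $\nu_0(\mu)$, where $\kappa_1=1/\beta_1+\OO(\mu)$ and $\kappa_2=\mathrm{const}+\OO(\mu)$.
\end{enumerate}
The function $\nu_0$ has an asymptotic expansion in powers of $\mu$, and $\nu_0\equiv0$ in the conservative case. Moreover, for $|\nu-\nu_0(\mu)|\le K_0\mu$,
\begin{equation}\label{dnu}
\partial_\nu\bar D=\mathcal I\cosh^{1+\frac2{\beta_1}}(\beta_1u)+\OO(\sqrt\mu),\qquad
\mathcal I=\frac1{\beta_1}\sqrt{\frac{\beta_1+1}{\gamma_2}}\int_\R\frac{ds}{\cosh^{2+2/\beta_1}s}.
\end{equation}
The remainders are uniform for $|u|\le T_0$, $\theta\in\R$, and each of their $\theta$-derivatives satisfies a bound of the same order.
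\end{theorem}

Averaging in $\theta$ and using~\eqref{dnu}, one sees that $\mathcal C^*\ne0$ exactly when (B) holds with $(m,n)=(1,0)$. In that case the theorem replaces the error in~\eqref{known} by $\OO(\sqrt\mu)$ and gives all further terms. When $\mathcal C^*=0$ it still gives the true size of the splitting. In particular, a splitting which is $\OO(e^{-C/\sqrt\mu})$ for every $C$ vanishes identically.

\begin{proposition}\label{sharp}
Alternative (A) occurs, and so does alternative (B) with every pair $(m,n)$, already among conservative polynomial families. For $k=1$ the error $\OO(\sqrt\mu)$ in~\eqref{mainformula} cannot be replaced by $o(\sqrt\mu)$.
\end{proposition}

\subsection{Exponentially small splitting and summability}

Complete expansions of an exponentially small splitting were obtained for area preserving maps by Gelfreich~\cite{Gel99} and by Gelfreich and Br\"annstr\"om~\cite{GB08}. Numerical evidence that such series are Gevrey is given in~\cite{GS08}. An expansion alone does not give a statement like Theorem~\ref{main}, since all its coefficients might vanish while the splitting does not.

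The one-dimensional connection of~\eqref{family} was studied in~\cite{BCS13}, and its Stokes constant was computed rigorously for some examples in~\cite{BCGS23}. For that connection, Kristiansen~\cite{Kri26} removed the logarithmic error and conjectured a dichotomy between convergence of the formal connection and a nonzero leading term. Theorem~\ref{main} is the corresponding dichotomy for the two-dimensional connection, where the exponential rate can also change. We do not treat the one-dimensional problem.

Our proof uses no inner equation and no matching. We let $\mu$ make more than a full turn around the origin, and we construct a third, complex, invariant surface which tends to both equilibria. It exists for a complex value of $\nu$. Its failure to close up is measured by a function of $\mu$ whose two determinations are exponentially close. Such a function is the Borel sum of its asymptotic series, so it vanishes if the series does.

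This idea comes from the unfolding of parabolic fixed points in one complex variable. Slanted strips between the poles of the time coordinate were used there by Lavaurs~\cite{Lav89} and by Marde\v si\'c, Roussarie and Rousseau~\cite{MRR04}. Christopher and Rousseau~\cite{CR14} proved summability of the resulting modulus by comparing its two determinations with objects attached to the hyperbolic fixed points, and we follow that pattern. The Ramis--Sibuya theorem is also a standard tool in singular perturbations; see~\cite{FS13}. From~\cite{BCS18a} we take the description of the manifolds as graphs, the weighted Fourier norms and the representation of the difference of two solutions, an approach related to that of Sauzin~\cite{Sau01}. We prove the versions we need.

\subsection{Heteroclinic orbits}

Splitting estimates are the main input in the proofs that~\eqref{family} has Shilnikov orbits~\cite{DIKS13,BIS20}. The paper~\cite{BIS20} also finds, for generic singularities, at least two heteroclinic orbits for parameters in an exponentially thin wedge. Call a heteroclinic orbit \emph{primary} if it corresponds to a zero of $\bar D(0,\cdot,\mu,\nu)$. We obtain the number of these orbits and the width of the wedge.

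\begin{corollary}\label{wedge}
In case (B), let $\mathcal E=|\mathcal C_0|\mu^{n-\frac12-\frac1{\beta_1}}e^{-\frac{m\alpha_0\pi}{2\beta_1\sqrt\mu}}$. For small $\mu>0$, the values of $\nu$ with $|\nu-\nu_0|\le K_0\mu$ which have a primary heteroclinic orbit form an interval with endpoints $\nu_0\pm\mathcal I^{-1}\mathcal E(1+\OO(\sqrt\mu))$. There are never more than $2m$ such orbits. For $\nu=\nu_0(\mu)$ there are exactly $2m$, all transverse.
\end{corollary}

\begin{proof}
Put $\sigma=\mathcal I(\nu-\nu_0)/\mathcal E$. At $u=0$, Theorem~\ref{main} gives, in the $C^2$ norm,
$$\bar D/\mathcal E=\cos(m\theta+\theta_0(\mu))+\sigma+(1+|\sigma|)\OO(\sqrt\mu).$$
If there is a zero then $|\sigma|\le2$, so $\bar D$ has exactly $2m$ critical points and at most $2m$ zeros. For $\sigma=0$ it has $2m$ simple zeros. Its maximum and minimum increase strictly with $\nu$, and they vanish at $\sigma=\mp1+\OO(\sqrt\mu)$.
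\end{proof}

Thus, if there are infinitely many primary orbits for each member of a sequence of parameters with $\mu\to0$ and $\nu=\OO(\mu)$, then (A) holds.

Section~\ref{sec:scheme} states the intermediate results and deduces Theorem~\ref{main} from them. Section~\ref{sec:exp} proves those that concern exponentially small terms. It relies on Theorems~\ref{exist} and~\ref{diff}, whose proofs are independent of it and are given in Sections~\ref{sec:param} and~\ref{sec:diff}.

\section{Set-up and scheme of the proof}\label{sec:scheme}

\subsection{Preliminary considerations}

Give weight one to $x,y,z$ and weight two to the parameters.

\begin{lemma}\label{prep}
There are a real analytic change of variables $(x,y,z)\mapsto(x,y,z-z_0(\mu,\nu))+\OO_3$, with $z_0=\OO(\mu)+\OO_2(\mu,\nu)$, and a new parameter $\eps=\mu+\OO_2(\mu,\nu)$ such that, with $Q=\eps-z^2$, the family becomes
$$\dot w=\big(\nu-\beta_1z-i(\alpha_0+\alpha_1\nu+\alpha_3z)\big)w+\hat f,\qquad \dot z=-Q+\gamma_2|w|^2+\hat h.$$
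Here $\hat f$ is in the ideal $(x,y,Q)$ and $\hat h$ is in the ideal $(x^2,xy,y^2,Q)$. All their terms have weight at least three, and those of weight three do not contain $\nu$.
\end{lemma}

\begin{proof}
A change $\mathrm{Id}+\OO_3$ only modifies terms of order at least three. Solve $\dot w=0$ for $w=w_*(z,\mu,\nu)=\OO_3$ and replace $w$ by $w-w_*$. The equilibria are now the zeros of $\dot z$ on the axis. By the Weierstrass preparation theorem, $\dot z|_{w=0}$ is a unit times $(z-z_0)^2-\eps$, with $z_0$ and $\eps$ as stated. Translate $z$ by $z_0$. On the axis the vector field vanishes where $Q=0$, so it is divisible by $Q$.

At the equilibrium $(0,0,z)$, $\eps=z^2$, the small eigenvalue has a left eigenvector $(e_1,e_2,1)$ with $e_j=\OO_2(z,\nu)$ analytic. Replace $z$ by $z+e_1x+e_2y$. This fixes the axis and makes $\partial_x\dot z$ and $\partial_y\dot z$ vanish at the equilibria, so on the axis they too are divisible by $Q$. Finally, $\hat f$ and $\hat h$ consist of terms of order at least three, multiples of $\eps w$ or $\eps z$, and terms $\OO_2(\eps,\nu)$. This gives the assertion on weights.
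\end{proof}

Put
$$\eps=\delta^2,\qquad P=\frac{i\pi}\delta,\qquad \omega=\frac{\alpha_0}{\beta_1},\qquad\lambda=2+\frac2{\beta_1},$$
and introduce coordinates $(t,\theta,\phi)$ by
\begin{equation}\label{coords}
z=\delta\coth\delta t,\qquad r=\frac{i\delta}{\sinh\delta t},\qquad (x,y)=r\sqrt{\frac{\beta_1+1+\phi}{\gamma_2}}\,(\cos\theta,\sin\theta).
\end{equation}
Then $r^2=Q=\partial_tz$ and $\partial_tr=-zr$. The poles are the points of $P\Z$. For $\delta>0$, the real region between the equilibria is
\begin{equation}\label{svar}
t=P/2+s/\delta,\quad s\in\R,\qquad\text{where}\qquad z=\delta\tanh s,\quad r=\delta/\cosh s.
\end{equation}
For real variables one computes $\dot\theta=\im(\dot w/w)$ and
$$a:=\dot t=\beta_1+\phi+\frac{\hat h}Q,\qquad
\dot\phi=2(\beta_1+1+\phi)\Big(\nu+z\phi+\re\frac{\hat f}w+\frac{z\hat h}Q\Big).$$
By Lemma~\ref{prep}, these expressions extend to holomorphic functions of $(r,z,\nu,\phi)$ near zero and $|\im\theta|\le2$. The vector field is $a(\partial_t-\Omega\partial_\theta+N\partial_\phi)$, with
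\begin{equation}\label{ON}
\begin{aligned}
\Omega&=\frac{\alpha_0}{\beta_1+\phi}+\OO_1(r,z,\nu),\\
N&=\frac{2(\beta_1+1+\phi)}{\beta_1+\phi}(\nu+z\phi)+\OO_2(r,z,\nu).
\end{aligned}
\end{equation}
Hence a graph $\phi=\phi(t,\theta)$ is invariant when
\begin{equation}\label{PDE}
\partial_t\phi=\Omega(\phi)\,\partial_\theta\phi+N(\phi).
\end{equation}
We allow $P$ and $\nu$ to be complex. \emph{Equation~\eqref{PDE} is the same for $P$ and $-P$.} If $\phi$ is a solution, so is its \emph{shift} $\phi(t+P,\theta+\pi)$. Its \emph{conjugate} $\overline{\phi(\bar t,\bar\theta+\pi)}$ is a solution for $(\pm\bar P,\bar\nu)$.

Let $d(t)=\mathrm{dist}(t,P\Z)$ and $\eta(t)=|\delta|+1/d(t)$. For $F=\sum_lF^{[l]}(t)e^{il\theta}$, with $t$ in a given set, define
$$\|F\|_k=\sum_{l\in\Z}e^{|l|}\sup_t\frac{|F^{[l]}(t)|}{\eta(t)^k},\qquad |F(t)|_\infty=\max_{\theta\in\R}|F(t,\theta)|,\qquad\langle F\rangle=F^{[0]}.$$
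Note that $\|FG\|_{j+k}\le\|F\|_j\|G\|_k$.

Set $T=\beta_1T_0+2$ and $K=2T+5$. Three large constants $M,R,P_0$ will be chosen, in this order. The letters $C,c$ denote positive constants independent of $P,\nu,t$. In Theorems~\ref{exist} and~\ref{diff} and their proofs they are also independent of $R$; elsewhere $R$ is fixed. We write $F\asymp G$ if $cG\le F\le CG$, and $F\simeq G$ if $F-G=\OO(e^{-c|P|})$ for real $\theta$.

\subsection{Parameterizations of the invariant manifolds}

Let $\psi=\arg P$ and
$$\Sigma=\{|P|>P_0,\ |\psi|<3\pi/4\},\qquad\Sigma^+=\{P\in\Sigma:\psi>\pi/4\}.$$
The sector $\Sigma^+$ contains the values with $\delta>0$. If $P\in\Sigma^+$, then $-P\in\Sigma$. For $P\in\Sigma^+$ define
$$\nn(t)=\re t+K|\im t|,\qquad\DD^\sta=\{t:\nn(t-p)>R\ \text{ for all }p\in P\Z\},\qquad\DD^\uns=-\DD^\sta.$$
For $P\in\Sigma$ we use real oblique coordinates
$$t=\X+\Y v,\qquad v=i-\tan(\psi/2).$$
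Thus $\Y=\im t$, $|v|<3$ and $\X(P)=|P|$. Define
$$b(\Y)=\min\Big(K|\Y|,\ \frac34|P|+\frac{|\Y|}{16}\Big),\qquad S=\{\X>R-b(\Y)\},\qquad\DD^*=S\cap(P-S).$$
The set $\DD^*$ is a slanted strip which passes between the poles $0$ and $P$ and widens away from them. Its two ends correspond to the two equilibria.

\begin{theorem}\label{exist}
\begin{enumerate}
\item For $P\in\Sigma^+$ and $|\nu|\le2M|\delta|^2$, equation~\eqref{PDE} has solutions $\phi^\uns,\phi^\sta$ on $\DD^\uns,\DD^\sta$, each equal to its shift. For $\delta>0$ and real $\nu$, their graphs over~\eqref{svar} are the two-dimensional manifolds of $\bar S_-$ and $\bar S_+$. For $|\nu|\le M|\delta|^2$, the difference $\Delta=\phi^\uns-\phi^\sta$ satisfies
\begin{equation}\label{dDelta}
\partial_\nu\Delta(P/2+s/\delta,\theta)=\frac\lambda\delta\cosh^\lambda s\int_\R\frac{d\sigma}{\cosh^\lambda\sigma}+\OO(1),\qquad|\im\theta|\le1,
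\end{equation}
if $s=0$, or if $\delta>0$ and $s\in[-T,T]$.
\item For $P\in\Sigma$ there is $\nu^*(P)$, with $|\nu^*|\le M|\delta|^2/4$, for which~\eqref{PDE} has a solution $\phi^*$ on $\DD^*$.
\end{enumerate}
These solutions satisfy $\|\phi\|_1+\|\partial_\theta\phi\|_2\le C$. They and $\nu^*$ are holomorphic in all their arguments. Conjugation maps each of them to the solution of the same name for the conjugate parameters; in particular $\nu^*(\bar P)=\overline{\nu^*(P)}$.
\end{theorem}

\subsection{The difference of two solutions}

Call these solutions and their shifts \emph{small}. A curve is \emph{admissible} if it is a piecewise linear graph $t(\Y)$ over an interval of values of $\Y=\im t$, with $|dt/d\Y|\le2K$. If $\phi_1,\phi_2$ are small solutions with the same parameters, then $H=\phi_2-\phi_1$ satisfies
\begin{equation}\label{lin}
\partial_tH=(\omega+f)\partial_\theta H+gH,
\end{equation}
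where
$$f=\Omega(\phi_1)-\omega,\qquad g=\int_0^1\big(\partial_\phi\Omega(\phi_1+\sigma H)\,\partial_\theta\phi_2+\partial_\phi N(\phi_1+\sigma H)\big)d\sigma.$$
By~\eqref{ON}, $\|f\|_1+\|g-\lambda z\|_2\le C$.

\begin{theorem}\label{diff}
Let $Z$ be one of the three domains, or an admissible curve in one of them, and let $\phi_1,\phi_2$ be small solutions on $Z$.
\begin{enumerate}
\item There is a \emph{Floquet pair} on $Z$: functions $\xi=\theta+\xi_0(t)+\tilde\xi$ and $\chi=\chi_0(t)+\tilde\chi$, with $\langle\tilde\xi\rangle=\langle\tilde\chi\rangle=0$, such that
$$\partial_t\xi=(\omega+f)\partial_\theta\xi,\qquad\partial_t\chi=(\omega+f)\partial_\theta\chi+g,$$
$$\|\partial_\theta\tilde\xi\|_1+\|\partial_\theta\tilde\chi\|_2+\|\xi_0'-\omega\|_1+\|\chi_0'-\lambda z\|_2\le C.$$
We say that it is \emph{normalized at} $t_1$ if $\xi_0(t_1)=\chi_0(t_1)=0$. When $\phi_1=\phi_2$ is $\phi^\sta$ or $\phi^*$ on its whole domain, we write $(\xi^\sta,\chi^\sta)$ or $(\xi^*,\chi^*)$. In these cases $\tilde\xi,\tilde\chi,\xi_0',\chi_0'$ are holomorphic in all arguments and have the same symmetries as the solution.
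\item Let $Z\subset\DD^*$ be a curve going from $t_1$ to $\Y=+\infty$, and normalize at $t_1$. Then, for real $\theta$,
$$H=\sum_{l\ge1}c_le^{\chi+il\xi},\qquad|c_l|\le Ce^{l/4}|H(t_1)|_\infty,$$
with constants $c_l$. Moreover, if $|\im(t-t_1)|\ge2/\omega$,
\begin{equation}\label{decay}
|H(t)|_\infty\le Ce^{-\omega|\im(t-t_1)|/2}\,|H(t_1)|_\infty.
\end{equation}
Estimate~\eqref{decay} also holds on curves in $\DD^*$ going from $t_1$ to $\Y=-\infty$.
\item Let $Z$ be a curve over $|\Y-\Y_*|\le h$. Suppose that two sets of data $(\phi_1,\phi_2,\nu)$, with the same $\eps$, differ on $Z$ by $\OO(e^{-ch})$ for real $\theta$. Then, for any Floquet pairs of these data, the functions $\tilde\xi,\tilde\chi,\xi_0',\chi_0'$ differ by $\OO(e^{-c'h})$ at $\Y=\Y_*$, $\theta\in\R$, for some $c'>0$.
\end{enumerate}
\end{theorem}

\subsection{The Stokes function}

Unlike $\phi^\uns$ and $\phi^\sta$, the solution $\phi^*$ need not equal its shift. The two can be compared on $S\cap(-S)=\{|\X|<b(\Y)-R\}$, which has an upper and a lower component, both convex. Indeed, on this set
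$$|P|-|\X|+b(\im P\pm\Y)>R+|P|/4-|P|/16,$$
so $P\pm t\in S$, and therefore $t,\,t+P\in\DD^*$. Define the \emph{jump}
$$J(t,\theta;P)=\phi^*(t+P,\theta+\pi;P)-\phi^*(t,\theta;P).$$
The upper component contains the convex set
$$\WW(P)=\big\{\Y\ge R,\ |\X|\le\min\big(2\Y,\ \tfrac58|P|+\tfrac1{16}\Y\big)\big\}.$$
Normalize $(\xi^*,\chi^*)$ at $t=2R$ and put $E_l=e^{\chi^*+il\xi^*}$.

\begin{proposition}\label{stokes}
Either $J\equiv0$ for all $P\in\Sigma$, in which case we set $m=\infty$, or there are an integer $m\ge1$ and a bounded holomorphic function $A\not\equiv0$ on $\Sigma$ such that
\begin{equation}\label{JA}
J/E_m=A(P)+\OO(e^{-c\Y})\qquad\text{for }t\in\WW(P),\ \Y\ge2R,\ \theta\in\R.
\end{equation}
\end{proposition}

We call $A$ the Stokes function. Say that a holomorphic function $F$ on $\Sigma$ is \emph{almost even} if $F=\OO(|P|)$ and $F(P)\simeq F(-P)$ on $\Sigma^+$.

\begin{lemma}\label{RS}
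An almost even function has an asymptotic expansion $\sum_{j\ge0}F_j\eps^j$ on closed subsectors of $\Sigma$, with $|F_j|\le C^{j+1}(2j)!$. If all $F_j$ vanish, then $F\equiv0$.
\end{lemma}

\begin{proof}
We use two classical results; see~\cite{LR16}. The Ramis--Sibuya theorem concerns bounded holomorphic functions on open sectors which cover a neighborhood of $P=\infty$. If their differences on the overlaps are $\OO(e^{-c|P|})$, they have a common Gevrey-1 asymptotic expansion in $1/P$. Watson's lemma says that a function with zero Gevrey-1 expansion on a sector of opening greater than $\pi$ is zero.

Apply the first result to $F(P)/P$ on $\Sigma$ and $F(-P)/P$ on $-\Sigma$. Then $F(P)$ and $F(-P)$ have the same expansion in the powers $P^{-j}$, $j\geq-1$, so only even powers appear. Recall that $\eps=-\pi^2/P^2$. The second result applies because $\Sigma$ has opening $3\pi/2$.
\end{proof}

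Thus $F$ is the Borel sum of its series in the direction $P>0$.

For $m<\infty$ we also need the size of $E_m$ in the real region. Put
$$B(P)=\chi_0^*(P/2)+im\,\xi_0^*(P/2),\qquad\Theta=2-\frac{\ell_++im\varpi_+}{\rho_+}.$$
The eigenvalues at $(0,0,\delta)$ are analytic in $(\delta,\nu)$, with $\ell_+=2\delta+\OO_2$, $\rho_+=\nu-\beta_1\delta+\OO_2$ and $\varpi_+=\alpha_0+\OO_1$. So $\delta\Theta$ is holomorphic in $(\delta,\nu/\eps)$. Changing the sign of $\delta$ exchanges the equilibria. Separating odd and even parts we get
\begin{equation}\label{Theta}
\Theta=\frac{\Theta_1}\delta+\Theta_0,\qquad\Theta_1=im\omega+\OO(\eps),\qquad\Theta_0=2+2\kappa_1-2im\kappa_2.
\end{equation}
The functions $\Theta_1,\kappa_1,\kappa_2$ are holomorphic in $(\eps,\nu/\eps)$, and $\kappa_1=1/\beta_1+\OO(\eps)$.

\begin{theorem}\label{summable}
The function $\nu^*/\eps$ is almost even. If $m<\infty$, so are $A$ and
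$$B_0=B-\tfrac12P\,\Theta_1-\Theta_0\log P,$$
where $\Theta_0,\Theta_1$ are evaluated at $\nu=\nu^*(P)$.
\end{theorem}

\subsection{Asymptotics of the difference. End of the proof of Theorem~\ref{main}}

For $\delta>0$ define $\nu_0=\re\nu^*(i\pi/\delta)$. In the next two statements $\nu=\nu_0$, $t=P/2+s/\delta$, and $(\xi^\sta,\chi^\sta)$ is normalized at $P/2$. This pair is then real for real $(s,\theta)$.

\begin{theorem}\label{real}
If $m<\infty$, then for $s\in[-T,T]$ and $\theta\in\R$,
\begin{equation}\label{Deltareal}
\Delta=2e^{\chi^\sta}\re\big(Ae^Be^{im\xi^\sta}\big)+\OO\big(e^{-(m\pi\omega/2+c)/\delta}\big).
\end{equation}
\end{theorem}

\begin{lemma}\label{outer}
On a complex neighborhood of $\{|s|\le T-1,\ s,\theta\in\R\}$, the functions $\phi^\sta$, $\xi^\sta-\theta-\omega s/\delta$ and $\chi^\sta$ have uniform asymptotic expansions in powers of $\delta$, with holomorphic coefficients. Their terms of order zero are $0$, a function of $s$ alone, and $\lambda\log\cosh s$.
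\end{lemma}

\begin{proposition}\label{persist}
If $m=\infty$, alternative (A) holds.
\end{proposition}

\begin{proposition}\label{conservative}
In the conservative case $\nu^*\equiv0$.
\end{proposition}

\begin{proof}[End of the proof of Theorem~\ref{main}]
By Theorem~\ref{summable} and Lemma~\ref{RS}, $\nu_0/\eps$ has an expansion in powers of $\eps$, which can be differentiated term by term. Along this curve $\mu=\eps+\OO(\eps^2)$. So we may take $\mu$ as its parameter, and $\nu_0/\mu$ and $\delta/\sqrt\mu=1+\OO(\mu)$ have expansions in powers of $\mu$. This gives the assertions on $\nu_0,\kappa_1,\kappa_2$. In view of Propositions~\ref{persist} and~\ref{conservative}, it remains to prove~\eqref{mainformula} when $m<\infty$, and~\eqref{dnu}.

Since $A$ is almost even and $A\not\equiv0$, its series has a first nonzero term $A_n\eps^n$. This defines $n$. For $\delta>0$ we have $\bar P=-P$, and so $\nu^*\simeq\nu_0$. Theorem~\ref{summable} and~\eqref{Theta} give
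\begin{equation}\label{amplitude}
Ae^B\sim\mu^{n-1-\kappa_1}e^{im\kappa_2\log\mu}\,e^{-\frac{m\pi\omega}{2\sqrt\mu}}\sum_{j\ge0}a_j\mu^{j/2},\qquad a_0\ne0.
\end{equation}
Every derivative in $(s,\theta)$ of the remainder in~\eqref{Deltareal} is bounded for $|s|\le T-1$, by Cauchy's estimates. Use the interpolation inequality $\|F\|_{C^j}\le C\|F\|_{C^0}^{1-j/k}\|F\|_{C^k}^{j/k}$ with $k$ large. It shows that each derivative satisfies the bound in~\eqref{Deltareal}, with a smaller $c$.

Now undo the change of Lemma~\ref{prep}, writing $\theta'$ for the angle in~\eqref{coords}. The original variables $u$, $\theta$ and $|w|/\sqrt\mu$ are analytic functions of $(s,\theta',\phi,\sqrt\mu,\nu/\mu)$, of the form
\begin{equation}\label{back}
\begin{gathered}
\beta_1u=s+k_0\sqrt\mu\cosh^2s+\OO(\mu),\qquad\theta=\theta'+\OO(\mu),\\
\frac{|w|}{\sqrt\mu}=\frac1{\cosh s}\sqrt{\frac{\beta_1+1+\phi}{\gamma_2}}+\OO(\mu),
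\end{gathered}
\end{equation}
with $k_0=\partial_\mu z_0(0,0)$. Let $(s,\theta')$ be the point of the stable graph which lies over $(u,\theta)$. The implicit function theorem gives
$$\bar D=\sqrt\mu\,\mathcal K\,\Delta(s,\theta')+\OO(\|\Delta\|_{C^1}^2),\qquad
\mathcal K=\frac{1+\OO(\sqrt\mu)}{2\sqrt{\gamma_2(\beta_1+1)}\cosh(\beta_1u)},$$
where $\mathcal K$ is an analytic function of $\sqrt\mu$, $\nu/\mu$ and the $1$-jet of the stable graph. By Lemma~\ref{outer}, $s,\theta'$ and $\mathcal K$ have expansions in $\sqrt\mu$. So do the remainders in
$$\chi^\sta=\lambda\log\cosh(\beta_1u)+\OO(\sqrt\mu),\qquad\xi^\sta=\theta+\frac{\alpha_0u}{\sqrt\mu}+L(u)+\OO(\sqrt\mu),$$
where the second formula defines $L$. Substituting these expansions and~\eqref{amplitude} into~\eqref{Deltareal} gives~\eqref{mainformula}, with $\mathcal C_0=a_0/\sqrt{\gamma_2(\beta_1+1)}$.

For~\eqref{dnu}, differentiate $|w|$ on each manifold with respect to $\nu$, at fixed $(u,\theta,\mu)$. As functions of $(s,\theta',\delta,\nu)$, the solutions $\phi^{\uns,\sta}$ are $\OO(\delta)$. Cauchy's estimates give $\partial_\delta\phi^{\uns,\sta}=\OO(1)$ and $\partial_\nu\phi^{\uns,\sta}=\OO(1/\delta)$. Also $\partial_\nu\delta=\OO(\delta)$, and the remainders in~\eqref{back} have $\nu$-derivatives $\OO(1)$. Hence
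$$\partial_\nu\bar D=\frac{\sqrt\mu\;\partial_\nu\Delta|_{s=\beta_1u,\ \theta'=\theta}}{2\sqrt{\gamma_2(\beta_1+1)}\cosh(\beta_1u)}+\OO(\sqrt\mu),$$
and~\eqref{dDelta} gives~\eqref{dnu}. This holds for $\theta$ in a complex strip, so it can be differentiated in $\theta$.
\end{proof}

\section{The exponentially small behavior}\label{sec:exp}

\subsection{The Stokes function. Proof of Proposition~\ref{stokes}}\label{sec:stokes}

Let $t\in\WW$ have $\Y\ge2R$. Let $Z$ be the broken line which goes from $t_1=Rv$ to $t$, returns to the axis $\X=0$ with $|d\X/d\Y|=1$, and then follows this axis upwards. It is admissible and lies in $\WW$. Apply items 1 and 2 of Theorem~\ref{diff} on $Z$ to $\phi_1=\phi^*$ and $\phi_2=\phi^*+J$. We get
$$J=\sum_{l\ge1}c_le^{\chi+il\xi},\qquad|c_l|\le Ce^{l/4},\qquad |e^{i\xi}|+|J|\le Ce^{-\omega\Y/2}.$$
Compare these data with $(\phi^*,\phi^*)$ by item 3, with $h=(\Y_*-R)/2$. It follows that $\xi-\xi^*$ and $\chi-\chi^*$ tend to constants along $Z$, at the rate $e^{-c\Y}$. The constants are uniformly bounded, because the segment from $2R$ to $t_1$ lies in $\DD^*$.

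Therefore, if $c_l=0$ for $l<k$, then $J/E_k=A_k+\OO(e^{-c\Y})$ on $Z$. Here $A_k$ is bounded uniformly in $P$, and it vanishes exactly when $c_k$ does. The number $A_k$ is a limit along the axis, which all the curves $Z$ share. By induction on $k$, the first index $m(P)\le\infty$ with a nonzero coefficient does not depend on $Z$, and neither do the $A_k$ with $k\le m(P)$.

Put $m=\min_{P\in\Sigma}m(P)$. If $m=\infty$, then $J$ vanishes on the upper component by analytic continuation, and on the lower one by conjugation. Otherwise $A=A_m$ satisfies~\eqref{JA} and is not identically zero. For $P$ near a given $P_1$, the points $\Y v(P_1)$ with $\Y\ge2R$ lie in $\WW(P)$. So $A$ is locally a uniform limit of holomorphic functions.\qed

\subsection{Comparison of the two determinations. Proof of Theorem~\ref{summable}}

Let $P\in\Sigma^+$. We compare the solutions along the line of poles, passing to the right of $0$:
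$$\Lambda:\quad t(\Y)=\frac{\Y}{\im P}\,P+\max(0,2R-|\Y|),\qquad|\Y|\le\tfrac58\im P.$$
Let $\Lambda'$ and $\Lambda''$ be its parts with $|\Y|\le\frac9{16}\im P$ and $|\Y|\le\frac12\im P$. Let $\Gamma^\sta$ be $\Lambda$ continued downwards by the ray $-\frac58P-\R_+v$, and let $\Gamma^\uns=P-\Gamma^\sta$. Both curves are admissible, and
\begin{equation}\label{incl}
\Gamma^\sta\subset\DD^*\cap\DD^\sta,\qquad\Gamma^\uns\subset\DD^*\cap\DD^\uns.
\end{equation}
Indeed, on $\Gamma^\sta$ we have $\X+K|\Y|\ge2R$ and $|\X|\le\frac58|P|$, so $\Gamma^\sta\subset\DD^*$. A point $t=\sigma P-\sigma'v$, with $\sigma\in\R$ and $\sigma'\ge0$, has $|\arg t|\le3\pi/4$. Hence $\nn(t)\ge|t|\ge c|\sigma P|$. This gives $\nn(t-p)>R$ for $t\in\Gamma^\sta$ and $p\in P\Z$, except when $t\in\Lambda$ and $p=0$. In that case $\nn(t)\ge2R$ directly. The second inclusion follows from the first.

\emph{Step 1: the solutions.} Take $\nu=\nu^*(P)$, and put
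$$H^\uns=\phi^\uns-\phi^*,\qquad H^\sta=\phi^\sta-\phi^*.$$
By~\eqref{decay} on $\Gamma^\sta$ and $\Gamma^\uns$, we have $H^\sta\simeq0$ on $\Lambda'$ and $H^\uns\simeq0$ on $P-\Lambda'$. Conjugating the same statements for $-\bar P\in\Sigma^+$ gives their analogues for $-P$. Since $\phi^\uns$ equals its shift, we obtain for both signs
\begin{equation}\label{close}
\begin{aligned}
\phi^*(t,\theta;\pm P)&\simeq\phi^\sta(t,\theta;\nu^*(\pm P)),&&t\in\Lambda',\\
\phi^*(t\pm P,\theta+\pi;\pm P)&\simeq\phi^\uns(t,\theta;\nu^*(\pm P)),&&t\in-\Lambda'.
\end{aligned}
\end{equation}
Take $t=\pm P/2$ in the first line and $t=\mp P/2$ in the second. By shift invariance, $\Delta(P/2,\cdot)\simeq0$ for both values $\nu=\nu^*(\pm P)$. By~\eqref{dDelta}, $\nu^*(P)\simeq\nu^*(-P)$. So $\nu^*/\eps$ is almost even. By Cauchy's estimate in $\nu$, we may now use $\nu^*(P)$ for both signs on the right of~\eqref{close}.

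\emph{Step 2: the function $A$.} Let $m<\infty$. Apply item 3 of Theorem~\ref{diff}, with $h=\im P/16$, to the three solutions $\phi^*(\cdot;P)$, $\phi^*(\cdot;-P)$ and $\phi^\sta$. Their functions $\tilde\xi,\tilde\chi,\xi_0',\chi_0'$ are exponentially close on $\Lambda''$. This curve contains the normalization point $2R$. Integrating from there gives
\begin{gather}
E_m(t,\theta;-P)/E_m(t,\theta;P)\simeq1\qquad\text{on }\Lambda'',\label{Eclose}\\
B(P)-B(-P)\simeq\Pi:=\int_{\Lambda''}(\chi_0^\sta+im\xi_0^\sta)'\,dt.\label{Bclose}
\end{gather}
Take $t=\sigma P$ with $\sigma\in(0,1/2]$ fixed. This point lies in $\WW(P)$, $\WW(-P)$ and $\pm\Lambda'$. By~\eqref{close}, $J(t,\theta;P)\simeq\Delta\simeq J(t,\theta;-P)$, with an exponential rate independent of $\sigma$. On the other hand, $|E_m|\ge ce^{-C\sigma|P|}$ at this point. Choose $\sigma$ small and divide by $E_m$. Then~\eqref{JA} and~\eqref{Eclose} give $A(P)\simeq A(-P)$.

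\emph{Step 3: the period.} We claim that $\Pi=i\pi\Theta$ for all $P\in\Sigma^+$ and $|\nu|<M|\delta|^2$. Both sides are holomorphic, so it is enough to consider $\delta>0$ and real $\nu$. The functions $(\xi_0^\sta)'$ and $(\chi_0^\sta)'$ are bounded, holomorphic and $P$-periodic. Hence they have limits as $\re t\to+\infty$, and their integrals over a period are $P$ times these limits.

Follow a real orbit on the stable manifold as its time $\tau$ tends to $+\infty$. The flow on this manifold is a planar focus. Since $|w|\asymp r$,
$$\delta\,\re t=-\rho_+\tau+o(\tau),\qquad\theta=-\varpi_+\tau+o(\tau).$$
The function $\xi^\sta$ is constant along the orbit, so $(\xi_0^\sta)'\to-\delta\varpi_+/\rho_+$.

The volume form is a constant multiple of $r^4dt\,d\theta\,d\phi$. The divergence is therefore $\frac d{d\tau}\log(ar^4)+a(\partial_\phi N-\partial_\theta\Omega)$. The equations of the Floquet pair give $\frac d{dt}(\chi^\sta-\log\partial_\theta\xi^\sta)=\partial_\phi N-\partial_\theta\Omega$ along the orbit. So the divergence equals
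$$\frac d{d\tau}\log\frac{a\,r^4e^{\chi^\sta}}{\partial_\theta\xi^\sta},$$
and it tends to $\ell_++2\rho_+$. Thus $\chi^\sta=(\ell_+-2\rho_+)\tau+o(\tau)$, and $(\chi_0^\sta)'\to\delta(2-\ell_+/\rho_+)$. Since $P\delta=i\pi$, the claim follows.

By~\eqref{Bclose} and~\eqref{Theta}, $B(P)-B(-P)\simeq P\Theta_1+i\pi\Theta_0$. The functions $\Theta_0,\Theta_1$ are almost even by Step 1, and $\log P-\log(-P)=i\pi$. Hence $B_0(P)\simeq B_0(-P)$. Finally, integrating along the segment from $2R$ to $P/2$, which lies in $\DD^*$, gives $B_0=\OO(|P|)$ on $\Sigma$.\qed

\subsection{Real parameters. Proof of Theorem~\ref{real}}

We keep $P\in\Sigma^+$ and $\nu=\nu^*(P)$ for the moment. Shift invariance of $\phi^{\uns}$ and $\phi^\sta$ gives the exact identities
\begin{align*}
H^\uns(P/2,\theta)&=J(P/2,\theta)+H^\uns(3P/2,\theta+\pi),\\
H^\sta(P/2,\theta)&=-J(-P/2,\theta+\pi)+H^\sta(-P/2,\theta+\pi).
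\end{align*}
The curve $\Gamma^\uns$ passes through $P/2$ and $3P/2$, and $\Gamma^\sta$ passes through $P/2$ and $-P/2$. By~\eqref{incl} and~\eqref{decay}, in each identity the norm $|\cdot|_\infty$ of the last term is at most $Ce^{-c|P|}$ times that of the left side. Hence
\begin{equation}\label{HJ}
\begin{aligned}
H^\uns(P/2,\theta)&=J(P/2,\theta)+\OO\big(e^{-c|P|}|J(P/2)|_\infty\big),\\
H^\sta(P/2,\theta)&=-J(-P/2,\theta+\pi)+\OO\big(e^{-c|P|}|J(-P/2)|_\infty\big).
\end{aligned}
\end{equation}
This also holds when $m=\infty$.

Now let $m<\infty$ and $\delta>0$. By Theorem~\ref{summable}, $|E_m(P/2,\theta)|\asymp|e^B|\asymp\delta^{-\lambda}e^{-m\pi\omega/(2\delta)}$. Call a term \emph{negligible} if it is bounded as the remainder in~\eqref{Deltareal}. By conjugation,
$$J(-P/2,\theta+\pi;P)=\overline{J(P/2,\theta;-P)}.$$
By~\eqref{JA}, \eqref{Eclose} and $A(P)\simeq A(-P)$, both values $J(P/2,\theta;\pm P)$ equal $A(P)E_m(P/2,\theta;P)$ up to negligible terms. Since $\Delta=H^\uns-H^\sta$, we get
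\begin{equation}\label{equator}
\Delta(P/2,\theta;\nu^*)=2\re\big(AE_m(P/2,\theta)\big)+\text{negligible}.
\end{equation}
The main term is real, and $\Delta(P/2,\theta;\overline{\nu^*})=\overline{\Delta(P/2,\theta;\nu^*)}$. By~\eqref{dDelta}, $\im\nu^*$ is negligible, and therefore~\eqref{equator} also holds at $\nu_0$. As in Step 2 above, $E_m(P/2,\theta)$ is $e^Be^{\chi^\sta+im\xi^\sta}$ times a factor $\simeq1$. This proves~\eqref{Deltareal} at $s=0$.

For other $s$, use~\eqref{lin} with $\phi_1=\phi^\sta$ and $\phi_2=\phi^\uns$. Its characteristics are the real level curves of $\xi^\sta$. We have $g=\OO(\delta)$ on a $t$-interval of length $\OO(1/\delta)$, so $\Delta=\OO(|e^B|)$ for $|s|\le T$. By interpolation $\partial_\theta\Delta\simeq0$. Thus $g$ is exponentially close to the coefficient of the data $(\phi^\sta,\phi^\sta)$. So $\Delta e^{-\chi^\sta}$ is constant along characteristics up to a factor $\simeq1$, which proves~\eqref{Deltareal}.\qed

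\subsection{Persistence. Proof of Proposition~\ref{persist}}

Let $J\equiv0$ and $P\in\Sigma^+$. By~\eqref{HJ}, $H^\uns$ and $H^\sta$ vanish at $P/2$. So $\Delta(P/2,\cdot)=0$ at $\nu^*(P)$ and, by conjugation and shift invariance, at $\nu^*(-P)$. By~\eqref{dDelta}, $\nu^*(P)=\nu^*(-P)$. Thus $\nu^*$ is a bounded, single valued function of $\eps$. It is therefore holomorphic at $0$, and it is real for real $\eps$. By~\eqref{decay} and analytic continuation, $\phi^*(\cdot;\pm P)=\phi^\sta$ near $\Lambda$.

For any $P\in\Sigma$, the domain $\DD^*$ contains the points of the strip $0\le\X\le|P|$ with $d(t)>CR$. As $J\equiv0$, the successive shifts of $\phi^*$ fit together into a shift invariant solution on $\{d(t)>CR\}$. When both $P$ and $-P$ lie in $\Sigma$ they give the same solution, since both continue $\phi^\sta$.

The map $t\mapsto(r,z)$ identifies $(\mathbb C\setminus P\Z)/2P\Z$ with $\{r^2+z^2=\eps,\ r\ne0\}$, and $\eta\asymp|r|+|z|$. We have thus a holomorphic function $\phi(r,z,\theta)=\OO(|r|+|z|)$, defined for small $(r,z)$ outside the curve $r(r^2+z^2)=0$. By Riemann's extension theorem it is holomorphic near $r=z=0$. For $\eps>0$ its real graph contains a circle of the stable manifold and consists of orbits going from one equilibrium to the other. So, with the equilibria added, it is the closure of both manifolds.

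Solving $|w|=r\sqrt{(\beta_1+1+\phi)/\gamma_2}$ for $r$, we write this surface as
$$\eps=r^2+z^2=\sum_{k\ge0}U_k(z,\theta)|w|^k,\qquad|U_k|\le C^{k+1}.$$
Fix a small real $z_1\ne0$. Near $(0,0,z_1)$ the local two-dimensional manifold is a graph $z=\zeta(x,y,\eps)$, with $\zeta$ analytic and $\partial_\eps\zeta=1/(2z_1)\ne0$ at that point. So the series is analytic in $(x,y,z)$ there. Hence $U_k$ contains only the harmonics $e^{il\theta}$ with $|l|\le k$ and $k-l$ even, first for $z$ near $z_1$ and then for all $z$. The series is therefore a convergent power series in $(w,\bar w,z)$. Its $2$-jet is $z^2+\gamma_2|w|^2/(\beta_1+1)$. Undoing the change of Lemma~\ref{prep} along the analytic curve $\nu_0$, and solving for $\mu$, gives $\mu=\mathcal U(x,y,z)$.\qed

\subsection{The conservative case. Proof of Proposition~\ref{conservative}}

Let $\mathcal Z$ be the graph of $\phi^*$ over $t\in P/2+\R v$, $\theta\in\R$, in the original variables. It is a cylinder of area $\OO(|\delta|^2)$ whose end circles shrink to the equilibria. The vector field is tangent to the complex surface containing $\mathcal Z$. So its contraction with $dx\wedge dy\wedge dz$ vanishes on $\mathcal Z$. This $2$-form is
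$$\iota_{X_\mu}(dx\wedge dy\wedge dz)+\nu^*(x\,dy-y\,dx)\wedge dz.$$
The first term is closed, hence exact on a ball, and has integral zero over $\mathcal Z$ by Stokes' theorem. By~\eqref{coords}, and since $\int r^4dt=\pm\frac43\delta^3$,
$$\int_{\mathcal Z}(x\,dy-y\,dx)\wedge dz=\pm\frac{8\pi(\beta_1+1)}{3\gamma_2}\,\delta^3+\OO(\delta^4)\ne0.$$
Therefore $\nu^*=0$.\qed

\subsection{Examples. Proof of Proposition~\ref{sharp}}

For $m\geq1$ and small $\varsigma$ consider
\begin{equation}\label{example}
\dot w=(\nu-z-i)w,\qquad\dot z=-\mu+z^2+|w|^2+\varsigma|w|^2\re(w^m).
\end{equation}
This family is divergence free for $\nu=0$. It already has the form of Lemma~\ref{prep}, with $\eps=\mu$, $\omega=1$ and $\lambda=4$. For $\varsigma=0$ we have $\phi^*=0$, and (A) holds. The fixed point constructions of Sections~\ref{sec:param} and~\ref{sec:diff} are uniform and holomorphic in $\varsigma$.

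The family is invariant under rotation by $2\pi/m$. This rotation preserves $J$ and multiplies $E_l$ by $e^{2\pi il/m}$. So the index $m(P)$ of Section~\ref{sec:stokes} is infinite or a multiple of $m$. Hence $A_m(P;\varsigma)=\lim J/E_m$ is bounded and holomorphic in $\varsigma$.

At $\varsigma=0$ one has $\partial_\varsigma\phi^*=\GG(2^{3+m/2}z\,r^m\cos m\theta)$, with the operator $\GG$ of~\eqref{G} below. Also $E_m=(r(2R)/r)^4e^{im(\theta+t-2R)}$. In $\WW$, the integrals which give the $m$-th harmonic of $\partial_\varsigma\phi^*$ and of its shift pass on opposite sides of the pole $0$. Those for the harmonic $-m$ coincide. So, up to a factor with a nonzero limit as $P\to\infty$, the derivative $\partial_\varsigma A_m(P;0)$ equals
$$\mathop{\mathrm{Res}}_{t=0}\big(e^{-imt}z\,r^{m+4}\big)=\frac{m^{m+4}}{(m+4)!}+\OO(\eps).$$
Thus $|A_m|\asymp|\varsigma|$ for small $\varsigma$. Taking $\varsigma=\varsigma_0\mu^n$ in~\eqref{example}, with $\varsigma_0\neq0$ small and real, realizes the pair $(m,n)$.

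Suppose that for one of these families the error for $k=1$ is $o(\sqrt\mu)$. Replace $\mu$ by $\mu+\mu^2$. This preserves the form~\eqref{family} and, at $u=0$, multiplies the main term by $1+\frac{m\pi}4\sqrt\mu+o(\sqrt\mu)$, with a change of phase $o(\sqrt\mu)$. For the new family the error is not $o(\sqrt\mu)$.\qed

\section{Parameterizations of the invariant manifolds. Proof of Theorem~\ref{exist}}\label{sec:param}

\subsection{The domains}

From $|\sinh\zeta|\asymp e^{|\re\zeta|}\min(1,\mathrm{dist}(\zeta,i\pi\Z))$ we get
\begin{equation}\label{sizes}
|r|\asymp\eta\,e^{-|\re\delta t|},\qquad|z|\le C\eta.
\end{equation}

\begin{lemma}\label{geom}
Each of the three domains is simply connected, and $\eta\le C/R$ on it. Every point $t$ lies on an admissible curve in the domain defined for all $\Y\in\R$. It is also the origin of a ray $t+\sigma v_t$, $\sigma\ge0$, in the domain, with $|v_t|\le3$, on which
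\begin{equation}\label{ray}
d(t+\sigma v_t)\ge c(d(t)+\sigma),\qquad|\re\delta(t+\sigma v_t)|\ge|\re\delta t|+c|\delta|\sigma-C.
\end{equation}
On $\DD^*$ one has $|\re\delta t|\ge|\delta\Y|/2-C$, and $\eta\to|\delta|$ as $|\Y|\to\infty$.
\end{lemma}

\begin{proof}
The domain $\DD^\sta$ lies to the right of a Lipschitz graph, and $d\ge R/(K+1)$ on it. With $t$, it contains the curve $t+K|\sigma|+i\sigma$, $\sigma\in\R$, and the ray with $v_t=1$. Each $t-p$ lies outside the fixed cone $\{\nn\le0\}$ around $\R_-$. This gives the first inequality in~\eqref{ray}. Choosing $p$ with $|\im(t-p)|\le|P|$ shows that $\re\delta t=\re\delta(t-p)\ge-C$. As $\re\delta\ge|\delta|/\sqrt2$, the second inequality follows. The case of $\DD^\uns$ is symmetric.

The domain $\DD^*$ lies between two disjoint $K$-Lipschitz graphs $\X=\X(\Y)$. Their convex combinations are admissible and fill it. By the symmetry $t\mapsto P-t$ we may assume $\X\le|P|/2$, and then $|\X|\le\frac34|P|+\frac1{16}|\Y|$. Let $j\ne0$ be an integer. If $|\Y|\ge2|jP|$, then $|t-jP|\ge|\Y|/2\ge c|t|$. Otherwise $|\X(t-jP)|\ge|jP|/8\ge c|t|$. Hence
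$$d(t)\asymp|t|\asymp|\X|+|\Y|\ge cR.$$
Take $v_t=v$ if $\Y\ge0$, and $v_t=-v$ otherwise. Along this ray $\X$ is constant and $|\Y|$ increases. So the ray stays in $\DD^*$ and the first inequality holds. The assertions on $\re\delta t$ follow from the identity $\re\delta t=-|\delta|(\Y-\X\sin\psi)$ and the bound on $|\X|$.
\end{proof}

\subsection{The linear operator}

Let $\mathcal L=\partial_t-\omega\partial_\theta-\lambda z$. We define a right inverse by
\begin{equation}\label{G}
(\GG F)^{[l]}(t)=r(t)^{-\lambda}\int^te^{il\omega(t-t')}\,r(t')^\lambda F^{[l]}(t')\,dt',
\end{equation}
with any branch of $r^\lambda$. For $l>0$ we integrate from $\Y=-\infty$, and for $l<0$ from $\Y=+\infty$, along the admissible curve of Lemma~\ref{geom}. For $l=0$ we integrate from infinity along the ray of that lemma.

On $\DD^{\uns,\sta}$ the paths are rays of fixed directions. So $\GG F$ is holomorphic and $\mathcal L\GG F=F$. On $\DD^*$ the horizontal sections have length $\OO(|P|+|\Y|)$ and the integrands decay exponentially. So each integral depends only on the end from which the path comes. For $l=0$ both ends are used, and they give the same result if
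$$\mathcal M(F):=\frac{\int r^\lambda\langle F\rangle\,dt}{\int r^\lambda\,dt}=0,$$
where the integrals are taken over $P/2+\R v$. On $\DD^*$ we apply $\GG$ only to such $F$.

\begin{lemma}\label{linear}
For $k=2,3$ we have $\|\GG F\|_{k-1}+\|\partial_\theta\GG F\|_k\le C\|F\|_k$. On $\DD^*$ we have $|\mathcal M(F)|\le C|\delta|^2\|F\|_2$. Both operators preserve holomorphic dependence on the parameters.
\end{lemma}

\begin{proof}
Along an admissible curve, $\log\eta$ and $\log|r|$ have Lipschitz constant at most $C/R$. For $l\ne0$ the exponential in~\eqref{G} has modulus $e^{-|l|\omega|\Y-\Y'|}$. So, for $R$ large,
\begin{equation}\label{modes}
\sup\frac{|(\GG F)^{[l]}|}{\eta^k}\le\frac C{|l|}\sup\frac{|F^{[l]}|}{\eta^k}.
\end{equation}
For $l=0$, \eqref{sizes} and~\eqref{ray} bound the integral of $|r|^\lambda\eta^k$ along the ray by
$$Ce^{-\lambda|\re\delta t|}\int_0^\infty\Big(|\delta|+\frac1{d(t)+\sigma}\Big)^{\lambda+k}e^{-c|\delta|\sigma}d\sigma\le C|r(t)|^\lambda\eta(t)^{k-1}.$$
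This proves the first bound.

On $P/2+\R v$ we have $\eta\le C|\delta|$ and $\int|r|^\lambda|dt|\le C|\delta|^{\lambda-1}$. Rotating this line onto the real axis of $s=\delta(t-P/2)$ gives
$$\Big|\int r^\lambda dt\Big|=|\delta|^{\lambda-1}\int_\R\cosh^{-\lambda}s\,ds.$$
The second bound follows.

Finally, near a given $(t,P)$ the paths can be chosen independent of $P$. On $\DD^*$ we take a compact arc followed by a fixed ray of the central line. This ray stays in the domain for nearby $P$, because the domain widens linearly. The integrals converge locally uniformly.
\end{proof}

\subsection{The fixed point equations}

Equation~\eqref{PDE} reads $\mathcal L\phi=\lambda\nu+\FF(\phi,\nu)$, where
$$\FF=(\Omega-\omega)\partial_\theta\phi+N-\lambda(\nu+z\phi).$$
Use the norm $\|(\phi,\nu)\|=\|\phi\|_1+\|\partial_\theta\phi\|_2+|\nu|/|\delta|^2$, and consider a ball of fixed radius, with $R$ large. By~\eqref{ON}, $\Omega-\omega=\OO(\eta)$ on this ball. The derivatives of $N-\lambda(\nu+z\phi)$ with respect to $\phi$ and $\nu$ are $\OO(\eta^2)$ and $\OO(\eta)$. These bounds hold in the Fourier norms, as one sees by expanding in powers of $(r,z,\nu,\phi)$. Hence
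\begin{equation}\label{Lip}
\begin{gathered}
\|\FF(0,0)\|_2\le C,\\
\|\FF(\phi_1,\nu_1)-\FF(\phi_2,\nu_2)\|_3\le C\|(\phi_1-\phi_2,\nu_1-\nu_2)\|.
\end{gathered}
\end{equation}
Only the second constant depends on the radius. Also $\|\cdot\|_2\le(C/R)\|\cdot\|_3$.

On $\DD^*$ consider the map
$$(\phi,\nu)\mapsto\big(\GG(\FF-\mathcal M(\FF)),\ -\lambda^{-1}\mathcal M(\FF)\big).$$
By Lemma~\ref{linear}, the image of zero has norm at most $M_*/2$, for some $M_*$ independent of $R$. We fix $M=4M_*+2K_0$. On the ball of radius $M_*$ the Lipschitz constant of the map is at most $C/R$. For $R$ large it has a unique fixed point $(\phi^*,\nu^*)$ there, and this solves~\eqref{PDE}.

On $\DD^{\uns,\sta}$ the same argument applies to $\phi\mapsto\GG(\lambda\nu+\FF(\phi,\nu))$, for $|\nu|\le2M|\delta|^2$. In all cases the iterates are holomorphic in all arguments and converge uniformly. The maps commute with conjugation and, on $\DD^{\uns,\sta}$, with the shift. This gives the symmetries. For $\delta>0$ and real $\nu$, they imply that $\phi^{\uns,\sta}$ are real on $P/2+\R$, where $\bar t=t-P$. On these real graphs $\dot t\ge\beta_1/2$. So their orbits tend to $\bar S_-$ in the past, or to $\bar S_+$ in the future, and the graphs parameterize the two-dimensional manifolds.

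For $|\nu|\le M|\delta|^2$, Cauchy's estimate and~\eqref{Lip} give $\|\frac d{d\nu}\FF(\phi^{\uns,\sta},\nu)\|_3\le C|\delta|^{-2}$. Hence
$$\partial_\nu\phi^{\uns,\sta}=\lambda\,\GG1+\OO(\eta^2/|\delta|^2).$$
At the points considered in~\eqref{dDelta} we have $\eta\le C|\delta|$. There the unstable and stable versions of $\GG1$ differ by $\delta^{-1}\cosh^\lambda s\int_\R\cosh^{-\lambda}\sigma\,d\sigma$. This proves~\eqref{dDelta}.\qed

\section{The difference. Proofs of Theorem~\ref{diff} and Lemma~\ref{outer}}\label{sec:diff}

\subsection{Existence of a Floquet pair}

Let $\GG_0$ be given by~\eqref{G} with $\lambda$ replaced by $0$ and with the mode $l=0$ omitted. If $Z$ is a curve, the integrals start at its lower end for $l>0$ and at its upper end for $l<0$. As in~\eqref{modes}, $\|\partial_\theta\GG_0F\|_k\le C\|F\|_k$ for $k=1,2$. Since $\|f\|_0\le C/R$, the equations
$$\tilde\xi=\GG_0\big(f+f\partial_\theta\tilde\xi\big),\qquad\tilde\chi=\GG_0\big(g-\lambda z+f\partial_\theta\tilde\chi\big)$$
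are contractions for the norms $\|\partial_\theta\tilde\xi\|_1$ and $\|\partial_\theta\tilde\chi\|_2$. Define
\begin{equation}\label{means}
\xi_0'=\omega+\langle f+f\partial_\theta\tilde\xi\rangle,\qquad\chi_0'=\langle g+f\partial_\theta\tilde\chi\rangle.
\end{equation}
This gives a Floquet pair. Holomorphy and the symmetries pass to the fixed points as in Section~\ref{sec:param}. Item 1 is proved.

\subsection{Expansion and decay}

Put
$$c_l=\frac1{2\pi}\int_0^{2\pi}He^{-\chi-il\xi}\,\partial_\theta\xi\,d\theta,\qquad l\in\Z.$$
The integrand $V$ satisfies $\partial_tV=\partial_\theta((\omega+f)V)$. So $c_l$ does not depend on $t\in Z$.

For $R$ large, $|\tilde\xi|$ and $|\partial_\theta\tilde\xi|$ are at most $1/4$ on $|\im\theta|\le1$. Hence $\theta\mapsto\theta+\tilde\xi$ is injective there. Its image contains the strip of half-width $3/4$, and it maps $\R$ into the strip of half-width $1/4$. Expanding $He^{-\chi}$ in a Fourier series in this new angle gives $H=\sum_lc_le^{\chi+il\xi}$ for real $\theta$. Moreover,
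\begin{equation}\label{cl}
|c_l|\le Ce^{|l|/4}\,e^{-\re\chi_0(t)+l\,\im\xi_0(t)}\,|H(t)|_\infty\qquad\text{for all }t\in Z.
\end{equation}
Write $Y=\im(t-t_1)$. For $R$ large we have $\im\xi_0\ge\frac34\omega Y$ and $|\chi_0|\le\frac14\omega Y$. Also $\chi_0'=-\lambda r'/r+\OO(\eta^2)$. By~\eqref{sizes} and the last assertion of Lemma~\ref{geom},
$$\liminf_{Y\to\infty}\frac{\re\chi_0}Y\ge\frac{\lambda|\delta|}2-C|\delta|^2>0.$$
As $H$ is bounded, letting $Y\to\infty$ in~\eqref{cl} gives $c_l=0$ for $l\le0$. Taking $t=t_1$ gives the stated bound for $l\ge1$. Therefore
$$|H(t)|_\infty\le C|H(t_1)|_\infty\,e^{\omega Y/4}\sum_{l\ge1}e^{l(1/2-3\omega Y/4)},$$
which implies~\eqref{decay} for $\omega Y\ge2$. On a downward curve the same argument applies with $l$ replaced by $-l$. Item 2 is proved.

\subsection{Dependence on the data}

Mark the second set of data with a check. Suppose that a periodic function is bounded and holomorphic on $|\im\theta|<1$, and $\OO(e^{-ch})$ on $\R$. Then its Fourier coefficients are $\OO(e^{-|l|/2-ch/2})$. Apply this first to $\phi_j-\check\phi_j$, and then to $f-\check f$ and $g-\check g$. It shows that the last two are exponentially small in $h$ for the norm
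$$|F|_*=\sum_l\sup_Z\frac{|F^{[l]}|}{\cosh(\omega(\Y-\Y_*)/2)}.$$
The difference $V$ of the two functions $\tilde\xi$ satisfies, on nonzero modes,
$$(\partial_t-\omega\partial_\theta)V=f\partial_\theta V+(f-\check f)\partial_\theta\check\xi.$$
Integrate the positive modes from the lower end of $Z$ and the negative ones from the upper end. At both ends $\sum_l|lV^{[l]}|\le C$. We get
$$|\partial_\theta V|_*\le Ce^{-\omega h/2}+\frac CR|\partial_\theta V|_*+C|f-\check f|_*.$$
The middle term can be absorbed into the left side. The same argument applies to $\tilde\chi$, with the additional source $g-\check g$. At $\Y=\Y_*$ the weight equals one, and~\eqref{means} then gives the bounds for $\xi_0'$ and $\chi_0'$. This completes the proof of Theorem~\ref{diff}.\qed

\subsection{Expansions away from the poles. Proof of Lemma~\ref{outer}}

Consider the set $\re s>-T$, $|\im s|<1$, $|\im\theta|<1$. There $t\in\DD^\sta$ and $\eta\le C\delta$, so $p=\phi^\sta/\delta$ is bounded. By~\eqref{ON},
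$$\Omega=\omega+\delta\Omega_1,\qquad\delta^{-2}N=\lambda p\tanh s+N_0+\delta N_1.$$
Here $\Omega_1,N_0,N_1$ are holomorphic in $\delta$, $\nu_0/\eps$, $\tanh s$, $1/\cosh s$, $\theta$ and $p$, and $N_0$ does not depend on $p$. Put $W=\partial_sp-\delta^{-2}N$. Equation~\eqref{PDE} and its average become
$$\partial_\theta p=\delta\,\frac W\Omega,\qquad(\partial_s-\lambda\tanh s)\langle p\rangle=\langle N_0\rangle+\delta\Big\langle N_1+\frac{W\Omega_1}\Omega\Big\rangle.$$
On bounded holomorphic functions in the half-strip, $\partial_s-\lambda\tanh s$ has the bounded inverse $F\mapsto-\cosh^\lambda s\int_s^{+\infty}F(\sigma)\cosh^{-\lambda}\sigma\,d\sigma$.

Suppose that $p$ has an expansion with bounded coefficients and remainder $\OO(\delta^k)$; this is true for $k=0$. By Cauchy's estimates the same holds for $W$ on a slightly smaller set. Recall that $\nu_0/\eps$ has a complete expansion, by Theorem~\ref{summable}. The two equations then give an expansion of $p$ with remainder $\OO(\delta^{k+1})$. Shrinking the set by $2^{-k-2}$ at step $k$, we obtain the complete expansion on a fixed set.

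For the Floquet pair we have, omitting the superscript,
$$1+\partial_\theta\tilde\xi=\frac{\xi_0'+\delta\partial_s\tilde\xi}\Omega,\qquad\partial_\theta\tilde\chi=\frac{\chi_0'+\delta\partial_s\tilde\chi-g}\Omega,$$
where $\Omega$ and $g$ now have complete expansions. Suppose that $\tilde\xi,\tilde\chi$ have expansions up to $\OO(\delta^k)$. Averaging gives expansions of $\xi_0',\chi_0'$ up to $\OO(\delta^{k+1})$, and the equations then give the same for $\tilde\xi,\tilde\chi$. Finally,
$$\tilde\xi,\tilde\chi=\OO(\delta),\qquad\xi_0'=\omega+\OO(\delta),\qquad\chi_0'=\lambda\delta\tanh s+\OO(\delta^2).$$
Integrating from $s=0$, with $dt=ds/\delta$, proves the lemma.\qed

\end{document}
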